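# A twistor space of algebraic dimension two over $5\mathbb{CP}^2$, and Moishezon twistor spaces with a single fundamental divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a twistor space of algebraic dimension two over the connected sum of five complex projective planes. Whether such a space exists over $n\mathbb{CP}^2$ for some $n>4$ was an open problem of Honda and Kreußler. For every $n\ge5$ we also construct a Moishezon twistor space over $n\mathbb{CP}^2$ whose half-anticanonical system has exactly one member, answering a question of Honda.

## 1. Introduction

A *twistor space* is a compact complex threefold $Z$ with a fixed-point-free antiholomorphic involution $\sigma$ and a smooth fibration $\pi:Z\to M$ by $\sigma$-invariant rational curves with normal bundle $\mathcal O(1)^{\oplus2}$, the *twistor lines*. These data are equivalent to a self-dual conformal structure on $M$ ([AHS], [Be, Ch. 13]).

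We write $F=-\frac12K_Z$ and $a(Z)$ for the algebraic dimension. The space is *Moishezon* if $a(Z)=3$. We put $0\mathbb{CP}^2=S^4$.

### Previous results

**Algebraic dimension two.** Over $4\mathbb{CP}^2$, twistor spaces with $a(Z)=2$ were constructed by Campana–Kreußler [CK2] and Honda–Itoh [HI]. Over $n\mathbb{CP}^2$ with $n\ge5$, the values $0$, $1$ and $3$ occur [DF, LB, Po].

Examples with $a(Z)=2$ and $n\ge 5$ were claimed in [Fu]. However, Honda and Kreußler [HK], building on [Kr], proved that these conditions force $h^0(F)\le1$, which rules those examples out. They left open whether $a(Z)=2$ can occur for $n>4$. The problem is restated in [H3, §1.1].

**Moishezon twistor spaces.** For $n\ge4$, those with $h^0(F)\ge2$ are classified. They are LeBrun's spaces [LB], the spaces of Campana–Kreußler [CK1], and the spaces with $h^0(F)=2$, whose classification was completed by Honda [H3]. Whether any others exist is left open in [H3, Table 1].

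### New results

**Theorem A.** *There is a twistor space $Z$ over $5\mathbb{CP}^2$ with $a(Z)=2$. It satisfies $h^0(F)=0$ and $h^0(-K_Z)=3$. After blowing up eight disjoint smooth rational curves, its anticanonical map becomes an elliptic fibration over $\mathbb P^2$.*

**Theorem B.** *For every $n\ge5$ there is a Moishezon twistor space over $n\mathbb{CP}^2$ with $h^0(F)=1$.*

Both existence questions therefore have affirmative answers. We do not decide whether $a(Z)=2$ occurs for $n\ge6$, or whether a Moishezon twistor space can have $h^0(F)=0$.

### Method

For $n\ge5$, Riemann–Roch gives no sections of positive multiples of $F$. Honda's idea in [H1] is to write down members of a higher multiple of $F$ as sums of divisors of low degree, and then to resolve their base curves.

For Theorem A we apply this idea to a nodal degeneration of the desired twistor space. The degeneration is built from the Möbius–Kantor configuration. Four reducible anticanonical divisors define an elliptic fibration on a blow-up of it, and this fibration survives a suitable smoothing.

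The idea of obtaining twistor spaces by smoothing singular spaces is due to Donaldson and Friedman [DF]. We need a version with nodes in place of normal crossings, and prove it in Section 2.

Throughout, *real* means compatible with $\sigma$, and $\Theta$ is the tangent sheaf. We use the following standard facts about a twistor space over $M=n\mathbb{CP}^2$ (see [Hi], [H3, §1.1]):

- $Z$ is simply connected and $H^1(\mathcal O_Z)=0$.
- $H^2(Z,\mathbb R)=\pi^*H^2(M,\mathbb R)\oplus\mathbb Rc_1(Z)$, and $\sigma^*$ acts on the two summands by $+1$ and $-1$.

We also use Hitchin's formula $c_1(Z)^3=16(2\chi(M)-3\tau(M))$, valid for every twistor space [Hi].

## 2. Twistor spaces by smoothing nodes

Let $\pi:W\to M=m\mathbb{CP}^2$ be a twistor space. Choose points $p_1,\dots,p_r$ on distinct twistor lines $L_1,\dots,L_r$. Let $\beta:X\to W$ be the blow-up of all $p_j$ and $\sigma p_j$, with exceptional planes $E_j$ and $\sigma E_j$.

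The strict transform $\ell_j$ of $L_j$ has normal bundle $\mathcal O(-1)^{\oplus2}$. Let
$$\kappa:X\to X_0$$
contract the curves $\ell_j$ to ordinary double points $o_j$. Then $\kappa^*\omega_{X_0}=\omega_X$ and $R\kappa_*\mathcal O_X=\mathcal O_{X_0}$. The involution descends to $X_0$, where its fixed points are exactly the $o_j$.

The projectivized tangent cone at $o_j$ is the smooth quadric $\mathbb P(N_{\ell_j})$. It has no real point, because $\ell_j$ has none. Hence its equation is a *definite* quadratic form on the real part of the Zariski tangent space.

The map $\kappa$ embeds $E_j$ and $\sigma E_j$. Their tangent planes at $o_j$ give disjoint lines of the quadric, so they are complementary.

**Proposition 2.1.** *Let $\mathcal X\to(T,0)$ be a real deformation of $X_0$ over a smooth base. If $t$ is real and sufficiently small, and $X_t$ is smooth without real points, then $X_t$ is a twistor space over $(m+r)\mathbb{CP}^2$. Small real deformations in $X_t$ of a twistor line $L\neq L_1,\dots,L_r$ of $W$ are twistor lines.*

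*Proof.* **Step 1: curves in $X_0$.** Let $M_0$ be the set of real curves of the following two kinds:

(a) the twistor lines of $W$ other than the $L_j$;

(b) the curves $\Gamma'\cup\sigma\Gamma'$, where $\Gamma'\subset E_j$ is a line through $o_j$.

We claim that each $\Gamma\in M_0$ is a local complete intersection in $X_0$, and that its normal bundle $N$ satisfies
$$\deg N=2,\qquad H^0(N(-q-\sigma q))=0\quad\text{for every smooth point }q\in\Gamma. \tag{1}$$

This is clear in case (a). In case (b), embed $(X_0,o_j)$ in $\mathbb C^4$ with coordinates $x_1,x_2,y_1,y_2$ such that
$$E_j=\{y=0\},\quad \sigma E_j=\{x=0\},\quad \Gamma'=\{y=0,\ x_2=0\},\quad\sigma\Gamma'=\{x=0,\ y_2=0\}.$$
The equation of $X_0$ has the form $\sum a_{ik}(x,y)x_iy_k$. If $v\neq0$ is tangent to $\Gamma'$, the real vector $v+\sigma v$ is not on the tangent cone. Hence $a_{11}(0)\ne0$, and $x_2,y_2$ generate the ideal of $\Gamma$ in $X_0$.

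Since $-K_X\cdot\Gamma'=2$, adjunction gives $\deg N|_{\Gamma'}=1$. Thus $N|_{\Gamma'}$ contains the subbundle $N_{\Gamma'/E_j}=\mathcal O(1)$ with trivial quotient, and likewise on $\sigma\Gamma'$. At the node these subbundles are spanned by the independent vectors $\partial/\partial x_2$ and $\partial/\partial y_2$.

A section vanishing at $q$ and $\sigma q$ lies in these subbundles. It therefore vanishes at the node too, and so is zero. This proves (1).

Since $\chi(N(-q-\sigma q))=0$, it follows that $H^1(N)=0$ and $h^0(N)=4$. The relative Douady space of $\mathcal X/T$ is therefore smooth over $T$ along $M_0$, of relative dimension four. Near $M_0$, its real locus is a manifold $\mathcal D$ with a submersion to $T^\sigma$. The vertical tangent vectors are the real sections of $N$.

**Step 2: $M_0$ is a compact open subset of the central fibre $\mathcal D_0$.** The curves (a) form an open subset diffeomorphic to $M\setminus\{\pi(p_j)\}$.

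Fix $j$ and omit it from the notation. Let $H\subset W$ be a small complex two-dimensional ball through $p$, transverse to $L$, so that $\pi|_H$ is a diffeomorphism onto its image. Its strict transform $\widetilde H$ misses $\ell$ and meets $E$ in a line $e$.

The curves (b) form a sphere $\Sigma$. Each meets $\widetilde H$ transversally in one point. Intersection with $\widetilde H$ thus defines a smooth map $\operatorname{ev}$ near $\Sigma$ in $\mathcal D_0$, which takes $\Sigma$ bijectively onto $e$.

By (1), a real normal section vanishing at a smooth point is zero. So $\operatorname{ev}$ is a local diffeomorphism along $\Sigma$. After shrinking $H$, it is a diffeomorphism from an open neighbourhood $\mathcal N$ of $\Sigma$ onto $\widetilde H$.

Consider the set of $h\in H\setminus\{p\}$ for which $\operatorname{ev}^{-1}(h)$ is the twistor line through $h$. It is open and closed. To see that it is nonempty, take a real holomorphic one-parameter deformation $L_s$ of $L$ with nonzero derivative. That derivative vanishes nowhere on $L$, so the $L_s$ sweep out a smooth surface. Their limit in $X$ is therefore a reduced curve $\ell+\Gamma'+\sigma\Gamma'$.

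Their flat limit in $X_0$ is generically reduced, is supported on $\Gamma=\Gamma'\cup\sigma\Gamma'$, and has Euler characteristic $1=\chi(\mathcal O_\Gamma)$. So it equals $\Gamma$, and $L_s\in\mathcal N$ for small real $s\ne0$.

Since $H\setminus\{p\}$ is connected, $\mathcal N\subset M_0$. Thus $M_0$ is obtained from $M$ by replacing $r$ balls by their complex blow-ups. It is a connected sum of $m+r$ copies of $\mathbb{CP}^2$, with orientations still to be determined.

**Step 3: nearby fibres.** By Ehresmann's theorem, a neighbourhood of $M_0$ in $\mathcal D$ is a fibre bundle over a neighbourhood of $0\in T^\sigma$, with fibres $M_t\cong M_0$.

Let $t$ be as in the statement. A curve in $M_t$ has at most one singular point, and such a point would be real. So all these curves are smooth and rational. By (1) and semicontinuity, their normal bundles are $\mathcal O(1)^{\oplus2}$.

A nonzero real section of such a bundle vanishes nowhere. Hence the evaluation map from the universal curve over $M_t$ to the connected manifold $X_t$ is a local diffeomorphism, and so a covering.

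A general point of $X_0$ lies on exactly one curve of $M_0$, and evaluation is a local diffeomorphism there. By properness, nearby points of $X_t$ also have exactly one preimage. The covering therefore has degree one, and $X_t$ is a twistor space over $M_t$.

Finally, $c_1(X_t)^3=c_1(X)^3=16(4-m-r)$. Hitchin's formula gives $\tau(M_t)=m+r$, so all summands are positively oriented. The last assertion of the proposition holds because $\bigcup_tM_t$ is open in $\mathcal D$. ∎

We next construct smoothings that preserve a given submanifold.

**Proposition 2.2.** *Assume $H^2(W,\Theta_W)=0$. Let $V\subset X\setminus\bigcup\ell_j$ be a real compact complex submanifold, possibly disconnected, with $H^1(\mathcal O_V)=0$. Assume that*
$$H^1(X,\Theta_X)\longrightarrow H^1(V,\Theta_X|_V) \tag{2}$$
*is surjective. Then there are a real deformation $\mathcal X\to T$ of $X_0$ over a neighbourhood of $0\in\mathbb C^r$ and a real embedding $V\times T\to\mathcal X$ over $T$, extending the inclusion of $V$, such that $X_t$ is a twistor space over $(m+r)\mathbb{CP}^2$ for all small $t\in\mathbb R_{>0}^r$.*

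*Proof.* We have $R\beta_*\Theta_X=\Theta_W\otimes\mathcal I$, where $\mathcal I$ is the ideal of the blown-up points. So $H^2(X,\Theta_X)=0$.

Also $\kappa_*\Theta_X=\Theta_{X_0}$ [Fr, §3]. The theorem on formal functions gives $R^1\kappa_*\Theta_X=0$, since $H^1(\ell_j,\Theta_X\otimes \operatorname{Sym}^kN_{\ell_j}^*)=0$ for all $k\ge0$. The local-to-global spectral sequence now gives $\operatorname{Ext}^2(\Omega_{X_0},\mathcal O)=0$ and an exact sequence
$$0\to H^1(X,\Theta_X)\to\operatorname{Ext}^1(\Omega_{X_0},\mathcal O)\to\mathbb C^r\to0. \tag{3}$$
The last map records the first-order smoothings of the nodes.

There is a real deformation $\mathcal X\to B$ with smooth base and surjective Kodaira–Spencer map. To obtain it, blow up enough conjugate pairs of general smooth points of $X_0$ to kill all vector fields. By the same computation, the Kuranishi space of this blow-up is smooth. The Kuranishi family is universal because there are no vector fields (see [Pa]), so $\sigma$ extends to an involution of it. The new exceptional planes persist [Ko2] and can be blown down in the family [FN]. Surjectivity follows because $H^1(\Theta\otimes\mathcal J)\to H^1(\Theta)$ is onto for the ideal $\mathcal J$ of a finite set.

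By definiteness and the real analytic Morse lemma with parameters, $\mathcal X$ is given near $o_j$ by
$$z_1^2+z_2^2+z_3^2+z_4^2+t_j=0. \tag{4}$$
Here $\sigma$ conjugates the $z_i$, and $t_j$ is a real holomorphic function on $B$. Up to nonzero constants, $dt=(dt_1,\dots,dt_r)$ is the Kodaira–Spencer map followed by the last map of (3).

The sequence
$$0\to\Theta_X|_V\to\Theta_{\mathcal X}|_V\to T_0B\otimes\mathcal O_V\to0$$
defines a map $\delta=(\delta_i):T_0B\to\bigoplus_i H^1(V_i,\Theta_X|_{V_i})$, where the $V_i$ are the components of $V$. On $\ker dt$ it is the Kodaira–Spencer map followed by (2). Hence $(\delta,dt)$ is surjective. In particular $H^1(V_i,\Theta_{\mathcal X}|_{V_i})=0$.

By Kodaira's theorem [Ko1], applied to graphs, the maps $V_i\to\mathcal X$ near the inclusion form a manifold $\mathcal H_i$ with tangent space $H^0(\Theta_{\mathcal X}|_{V_i})$. Each such map lands in a fibre. The differential of the resulting map $\mathcal H_i\to B$ has image $\ker\delta_i$.

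Since $(\delta,dt)$ is surjective, the fibre product $\mathcal H$ of the $\mathcal H_i$ over $B$ is smooth, and $t:\mathcal H\to\mathbb C^r$ is a submersion. This submersion is real, so it has a real holomorphic local section. Pull the family back along this section.

By (4), the fibres over small $t\in\mathbb R_{>0}^r$ are smooth and have no real points. Proposition 2.1 applies. ∎

**Lemma 2.3.** *Let $\mathcal L$ be a line bundle on $\mathcal X$. If $H^2(X,\Theta_X\otimes\kappa^*\mathcal L_0)=0$, then $H^2(X_t,\Theta_{X_t}\otimes\mathcal L_t)=0$ for all nearby smooth fibres.*

*Proof.* As above, $\operatorname{Ext}^2(\Omega_{X_0},\mathcal L_0)=0$. Serre duality gives $H^1(\Omega_{X_0}\otimes\omega_{X_0}\otimes\mathcal L_0^{-1})=0$. The sheaf $\Omega_{\mathcal X/T}$ is flat over $T$, since the fibres are reduced with hypersurface singularities. Apply semicontinuity and then Serre duality. ∎

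## 3. The Möbius–Kantor configuration in the flag threefold

### 3.1. Eight points on the three-sphere

Give $\mathbb C^2$ the standard Hermitian product, linear in the first variable. With $\rho=e^{2\pi i/3}$, put
$$e_0=(i,0),\qquad e_k=\tfrac1{\sqrt3}(1,\sqrt2\rho^k)\quad(k=1,2,3),\qquad U=\{\pm e_0,\dots,\pm e_3\}\subset S^3.$$
Reading $k$ cyclically in $\{1,2,3\}$, we have
$$\langle e_0,e_k\rangle=\langle e_{k+1},e_k\rangle=i/\sqrt3. \tag{5}$$
So for $w\in U$, the affine line $\Lambda_w=\{z:\langle z,w\rangle=i/\sqrt3\}$ contains exactly three points of $U$. These eight triples, the *blocks*, are
$$\pm\{e_1,e_2,e_3\},\qquad\pm\{e_0,e_k,-e_{k+1}\}\quad(k=1,2,3).$$
This is the classical Möbius–Kantor configuration. The list has the following properties.

- **(B1)** Each point lies in three blocks. Two distinct points lie in exactly one block, unless they are opposite, in which case they lie in none. Two blocks that are not opposite share a point.
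- **(B2)** For every choice of signs, $\{\epsilon_0e_0,\dots,\epsilon_3e_3\}$ contains a block.

For (B2), we may assume $\epsilon_0=+$. Then either $\epsilon_1=\epsilon_2=\epsilon_3$, or $(\epsilon_k,\epsilon_{k+1})=(+,-)$ for some $k$.

Consider the eight lines $\Lambda_w$ and the four *diameters* $\mathbb Ce_j$ as lines in $\mathbb P^2$.

- **(B3)** If two of these twelve lines meet on $S^3$, they meet at a point of $U$.

Indeed, the only pairs that share no point of $U$ are two diameters, $\Lambda_w$ and $\Lambda_{-w}$, and $\Lambda_w$ and $\mathbb Cw$. They meet at $0$, at infinity, and at $iw/\sqrt3$, respectively.

### 3.2. Eight conics

The twistor space of $\mathbb{CP}^2$ is the flag threefold
$$W=\{[x\otimes\xi]:\ x\in\mathbb C^3,\ \xi\in(\mathbb C^3)^*,\ \xi(x)=0\}\subset\mathbb P(\mathfrak{sl}_3),$$
with $\sigma$ induced by the conjugate transpose. It satisfies $-K_W=\mathcal O_W(2)$, $(-K_W)^3=48$ and $H^2(\Theta_W)=0$.

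A decomposition $\mathbb C^3=P\oplus P'$ with $\dim P=2$ determines the smooth conic
$$W\cap\mathbb P(\mathfrak{sl}(P))=\{[x\otimes\xi]\in W:\ x\in P,\ \xi(P')=0\}.$$
These conics are all equivalent under $\mathrm{PGL}_3$. Those with $P\perp P'$ for the standard positive Hermitian form are the twistor lines. So all have normal bundle $\mathcal O(1)^{\oplus2}$. Their stabilizers have dimension four, so all their first-order deformations are induced by $\mathfrak{sl}_3$.

Put $h(x,x')=x_1\bar x'_1+x_2\bar x'_2-x_3\bar x'_3$. For $u\in S^3$, set
$$x_u=(u,1),\qquad\xi_u=h(\cdot,x_u)=(\bar u,-1),\qquad p_u=[x_u\otimes\xi_u]\in W.$$
Then $\sigma p_u=p_{-u}$.

Let $\Lambda=\mathbb P(P)$ be one of the twelve lines. The form $h|_P$ is nondegenerate, since $P$ is spanned by null vectors $x_u,x_v$ with $h(x_u,x_v)\neq0$. Let $C_\Lambda$ be the conic associated with $P$ and its $h$-orthogonal complement. It projects isomorphically onto $\Lambda$, and it contains $p_u$ exactly when $u\in\Lambda$.

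For a diameter $\mathbb Ce_j$, the decomposition is also orthogonal for the positive form. Its conic is therefore the twistor line $L_j$ through $p_{\pm e_j}$. The other eight, the *block conics*, are permuted by $\sigma$.

Suppose $[x\otimes\xi]$ lies on two of the twelve conics. Then $[x]$ is the intersection point of the two lines, and $\xi$ is proportional to $h(\cdot,x)$. Thus $h(x,x)=0$, and (B3) shows that the point is $p_u$ for some $u\in U$. The two conics have different tangents there, since they project to different lines.

Let $X$ be the blow-up of $W$ at the eight points $p_u$, $u\in U$, with exceptional planes $E_u$. This is the situation of Section 2 with $m=1$ and $r=4$. We have shown that the strict transforms $C_1,\dots,C_8$ of the block conics are disjoint from each other and from the four curves $\ell_j$. Each block conic contains three of the blown-up points, so
$$N_{C_i/X}=\mathcal O(-2)^{\oplus2},\qquad -K_X\cdot C_i=-2. \tag{6}$$
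Put $V=C_1\sqcup\dots\sqcup C_8$.

**Lemma 3.1.** *The map $H^1(X,\Theta_X)\to H^1(V,\Theta_X|_V)$ is surjective.*

*Proof.* We first check that the plane configuration is infinitesimally rigid. Consider a deformation over $\mathbb C[\varepsilon]/(\varepsilon^2)$ in which all blocks stay collinear. Normalize the projective frame
$$x_{e_0}=(1,0,0),\quad x_{e_1}=(0,1,0),\quad x_{-e_0}=(0,0,1),\quad x_{-e_1}=(1,1,1).$$
The four blocks containing two frame points give
$$x_{-e_2}=(1,a,0),\quad x_{-e_3}=(0,b,1),\quad x_{e_3}=(c,1,1),\quad x_{e_2}=(1,1,d).$$
The other four give $a+b=1$ and $cd=bd=ac=1$. Hence $b=c=1-a$, $d=a$ and $a^2-a+1=0$. This polynomial has simple roots, so the deformation is induced by $\mathfrak{sl}_3$. The same holds for the points $[\xi_u]$, which form a configuration of the same kind in the dual plane.

The target of the map in the lemma is $\bigoplus_iH^1(N_{C_i/X})$, of dimension $16$. For a block conic $C$ with strict transform $C_i$, there is an exact sequence
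$$0\to N_{C_i/X}\to N_{C/W}\to\bigoplus_{p_u\in C}N_{C/W}|_{p_u}\to0.$$
It receives a natural map from the sequence
$$0\to\beta_*\Theta_X\to\Theta_W\to\bigoplus_uT_{p_u}W\to0.$$
So the kernel of the composite
$$\mathbb C^{24}=\bigoplus_uT_{p_u}W\to H^1(X,\Theta_X)\to\bigoplus_iH^1(N_{C_i/X}) \tag{7}$$
consists of the first-order motions of the $p_u$ for which each block stays on a first-order deformation of its conic.

Such a motion keeps the blocks collinear, both among the $[x_u]$ and among the $[\xi_u]$. After subtracting an element of $\mathfrak{sl}_3$, the $[x_u]$ are fixed, and $\xi_u$ moves to $\xi_u+\varepsilon\,\xi_u\circ\gamma$ for a single $\gamma\in\mathfrak{sl}_3$. The equation of $W$ then gives
$$\operatorname{tr}\bigl(\gamma\,(x_u\otimes\xi_u)\bigr)=0\qquad(u\in U).$$

The eight matrices $x_u\otimes\xi_u$ form a basis of $\mathfrak{sl}_3$. To see this, let $y_w$, for $w\in U$, be a linear form with
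$$y_w(x_z\otimes\xi_z)=3|\langle z,w\rangle|^2+2\operatorname{Re}\langle z,w\rangle-1\qquad(z\in S^3). \tag{8}$$
Such a form exists because the entries of $x_z\otimes\xi_z$ are $z_a\bar z_b$, $-z_a$, $\bar z_b$ and $-1$. By (5), the right side of (8) is $4$ at $z=w$ and $0$ at the other seven points of $U$.

Hence $\gamma=0$. The kernel of (7) has dimension at most $8$, so (7) is surjective. ∎

### 3.3. Four reducible anticanonical divisors

The forms $y_w$ are homogeneous coordinates on $\mathbb P(\mathfrak{sl}_3)$ whose coordinate points are the $p_w$. Define
$$s_j=y_{e_j}\,y_{-e_j}\in H^0(W,-K_W),\qquad j=0,1,2,3.$$
Let $Y\to X$ be the blow-up of $V$, with exceptional divisors $G_1,\dots,G_8$.

**Proposition 3.2.**

1. *The system $|-K_Y|$ is free and defines a surjection $f:Y\to\mathbb P^2$ with connected fibres.*
2. *$h^0(-K_Y)=3$ and $H^1(-K_Y)=0$.*
3. *The set $f(\bigcup G_i)$ is one-dimensional and is not contained in a line.*

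*Proof.* **Behaviour at $p_u$.** The plane of a block conic is spanned by its three coordinate points. If $w$ is not in the block, $y_w$ vanishes on the conic. If $w$ is in the block, the restriction of $y_w$ to the conic has simple zeros at the other two points.

Let $\tau_1,\tau_2,\tau_3$ be tangent vectors at $p_u$ to the three block conics through it. For $v\ne\pm u$, we have $dy_v(\tau_i)\ne0$ exactly when $v$ lies in the $i$-th block. By (B1), the $\tau_i$ therefore form a basis of $T_{p_u}W$. Moreover, each such $dy_v$ is a nonzero multiple of one of the dual coordinates $\eta_1,\eta_2,\eta_3$. Since $y_{-u}$ vanishes on all three conics, $dy_{-u}=0$ at $p_u$.

Thus all $s_j$ vanish to order at least two at every $p_u$, and they define sections of $-K_X$. These sections vanish on $V$, since no block contains an opposite pair.

Each of the three pairs $\pm v\ne\pm u$ meets two different blocks through $u$, and each of these blocks meets two such pairs. Hence three of the $s_j$ restrict on $E_u$, up to nonzero constants, to
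$$\eta_1\eta_2,\qquad\eta_2\eta_3,\qquad\eta_3\eta_1. \tag{9}$$
These span the conics through the three points of $E_u\cap V$, and they cut out those points as a reduced scheme. The fourth restriction lies in their span.

**The base scheme.** Let $[\alpha]\in W$ be a common zero of the $s_j$. By (B2), its nonzero coordinates are indexed by a subset of one block together with one further point $w$. Thus
$$\alpha=\alpha'+\lambda\,x_w\otimes\xi_w,\qquad \alpha'\in\mathfrak{sl}(P),\quad x_w\notin P,$$
where $P\oplus P'$ is the decomposition of the block.

Suppose $\lambda\ne0$. Since $\xi_w(P')\neq0$, we have $\alpha(P')=\mathbb Cx_w$. As $\alpha$ has rank one, the image of $\alpha'$ lies in $\mathbb Cx_w\cap P=0$. So either $[\alpha]=p_w$, or $\lambda=0$ and $[\alpha]$ lies on the block conic. Together with (9), this shows that the common zero set of the $s_j$ in $X$ is $V$.

The derivatives of the $s_j$ along $C_i$ are sections of $N^*_{C_i/X}\otimes\mathcal O(-K_X)$, which is trivial by (6). By (9) they span its fibre at a point of $C_i\cap E_u$, so they span it everywhere. Hence the base scheme is exactly $V$, and the $s_j$ generate $-K_Y$. They define a morphism $f:Y\to\mathbb P^3$.

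The same triviality shows that $f$ restricted to $G_i\cong C_i\times\mathbb P^1$ factors through the second factor.

**The image.** Blowing up a point lowers $(-K)^3$ by $8$. Blowing up a smooth rational curve $C$ changes it by $2K\cdot C-2$. Therefore
$$(-K_Y)^3=48-8\cdot8+8\cdot2=0,$$
and $\dim f(Y)\le2$.

By (9), $f$ maps the strict transform $\widetilde E_u$ birationally onto a plane, by the standard Cremona transformation. Hence $f(Y)$ is this plane. The finite part of the Stein factorization of $f$ is birational, because $f|_{\widetilde E_u}$ factors through it. So $f_*\mathcal O_Y=\mathcal O_{\mathbb P^2}$ and $h^0(-K_Y)=3$. This proves assertion 1.

The three exceptional curves of $\widetilde E_u$ lie in $\bigcup G_i$ and map onto the sides of a triangle. This proves assertion 3.

Mumford's vanishing theorem [Mu] states that $H^1(\mathcal L^{-1})=0$ if $\mathcal L$ is a globally generated line bundle on a complex projective manifold whose associated map has image of dimension at least two. It gives $H^2(-K_Y)\cong H^1(2K_Y)^*=0$. Also $H^3(-K_Y)\cong H^0(2K_Y)^*=0$. Finally,
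$$\chi(-K_Y)=\tfrac12(-K_Y)^3+3\chi(\mathcal O_Y)=3,$$
so $H^1(-K_Y)=0$. ∎

## 4. Proof of Theorem A

By Lemma 3.1, Proposition 2.2 applies to $V$. We obtain a family $\mathcal X\to T\subset\mathbb C^4$ containing $V\times T$. For small $t\in\mathbb R^4_{>0}$, the fibre $Z=X_t$ is a twistor space over $5\mathbb{CP}^2$.

Let $\mathcal Y$ be the blow-up of $\mathcal X$ along $V\times T$. Its central fibre $Y_0$ is $Y$ with the four curves $\ell_j$ contracted, so
$$H^q(Y_0,\omega_{Y_0}^{-1})=H^q(Y,-K_Y).$$
By Proposition 3.2 and cohomology and base change, the three anticanonical sections extend to the family, and $h^0(-K_{Y_t})=3$. They still have no common zero, so they define a morphism $f_t:Y_t\to\mathbb P^2$.

A general fibre of $f_0$ is smooth and connected, and it misses the nodes and the $G_i$. By adjunction it has genus one. These properties persist for nearby fibres of $\mathcal Y\to\mathbb P^2\times T$. Hence $f_t$ is an elliptic fibration whose general fibre $\Phi$ misses the exceptional divisors. In particular $a(Z)\ge2$.

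Regard $\Phi$ as a curve in $Z$. It satisfies $c_1(Z)\cdot\Phi=0$. For any effective divisor $D$ on $Z$, the class of $D+\sigma D$ is anti-invariant under $\sigma^*$, so it is a multiple of $c_1(Z)$. Therefore $(D+\sigma D)\cdot\Phi=0$, and $D$ is disjoint from the general fibre.

Applying this to polar divisors shows that every meromorphic function on $Z$ is constant on the general fibre. Hence $a(Z)=2$.

By (6), every anticanonical section of $Z$ vanishes on the eight curves. So $h^0(-K_Z)=h^0(-K_{Y_t})=3$.

Finally, a nonzero section $s$ of $F$ would also vanish on the eight curves. Then $s^2$ would give a section of $-K_{Y_t}$ vanishing on all the $G_i$, and $f_t(\bigcup G_i)$ would lie in a line. For small $t$ this contradicts assertion 3 of Proposition 3.2. Thus $h^0(F)=0$. ∎

## 5. Proof of Theorem B

### 5.1. Prescribing a fundamental divisor

Let $Q=\mathbb P^1\times\mathbb P^1$, with real structure $\sigma(w,z)=(1/\bar w,-1/\bar z)$. Statements like the next one are usually obtained from a relative Donaldson–Friedman construction, as in [KP]. We deduce the form we need from Section 2.

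**Proposition 5.1.** *Let $S$ be obtained from $Q$ by $n$ successive blow-ups of conjugate pairs of points, none lying over the circle $|w|=1$. Then $S$ is a real member of $|F|$ in some twistor space over $n\mathbb{CP}^2$.*

*Proof.* We use induction on $n$, requiring in addition that the twistor space $W\supset S$ satisfy:

(i) $H^2(\Theta_W)=H^2(\Theta_W(-S))=0$;

(ii) the curve $\{w=1\}\subset S$ is a twistor line.

For $n=0$, take the Segre embedding $Q\subset\mathbb P^3$.

Let $p\in S$ be the next centre and $L$ the twistor line through it. If $L\subset S$, then $L$ misses $\{w=1\}$, so $w$ is constant on $L$. This is impossible, since $w(p)\ne w(\sigma p)$. As $S\cdot L=2$, the line meets $S$ only at $p$ and $\sigma p$, transversally.

Form $X$ as in Section 2 with $r=1$. The strict transform $\widetilde S$ is the blow-up of $S$ at $p$ and $\sigma p$. It is disjoint from $\ell$, and $2\widetilde S\sim-K_X$.

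The bundle $\Theta_X(E)|_E$ is an extension of $\mathcal O(-2)$ by $\Theta_{\mathbb P^2}(-1)$, so it has no higher cohomology. Consequently $\Theta_X(E+\sigma E)$ has no higher direct images under $\beta$. Its direct image is a subsheaf of $\Theta_W$ of finite colength. Since $\widetilde S=\beta^*S-E-\sigma E$, we get
$$H^2(X,\Theta_X(-\widetilde S))=H^2(W,\Theta_W(-S))=0.$$

So (2) is surjective for $V=\widetilde S$, and Proposition 2.2 gives a twistor space containing $\widetilde S$. The equality $2[\widetilde S]=c_1$ persists under deformation. Since the Picard group embeds in the torsion-free group $H^2(\cdot,\mathbb Z)$, we have $\widetilde S\in|F|$. Lemma 2.3 gives (i), and the last assertion of Proposition 2.1 gives (ii). ∎

### 5.2. The surface

Let $C\subset Q$ be the real curve $w=z^2$. Curves of this type underlie the examples of [CK1]. Let $\Phi$ now denote the class of a fibre of $w$. Then $-K_Q=C+\Phi$ and $C\cdot\Phi=2$.

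Make the following blow-ups, each together with its conjugate:

1. Blow up $(0,0)$.
2. Twice more, blow up the point where the strict transform of $C$ meets the latest exceptional curve.
3. Blow up the intersection of the second and third exceptional curves.
4. Blow up $n-4$ general points of $C$.

Call the resulting surface $S$, and keep the name $C$ for the strict transform. The fibre over $w=0$ is
$$\Phi_0=A_1+A_2+2D_1+4D_2+2D_3. \tag{10}$$
Here $A_1$ is the strict transform of the original fibre. The curves $A_2,D_1,D_3,D_2$ are the first four exceptional curves, in that order. The curves $A_1$ and $A_2$ are disjoint $(-2)$-curves.

Every centre lies on $C$, except the pair in step 3. Hence
$$C^2=6-2n,\qquad -K_S\sim C+\Phi-D_2-\sigma D_2. \tag{11}$$

For $n\ge5$ we have $-K_S\cdot C=8-2n<0$, so every anticanonical curve would contain $C$. But $\Phi-D_2-\sigma D_2$ is not effective, because $D_2$ and $\sigma D_2$ lie in different fibres. Thus $h^0(-K_S)=0$.

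Let $Z\supset S$ be given by Proposition 5.1. The sequence $0\to\mathcal O_Z\to F\to\mathcal O_S(-K_S)\to0$ gives $h^0(F)=1$. It remains to show that $Z$ is Moishezon.

### 5.3. A pencil of surfaces

As in [H2], we look for an anticanonical pencil after blowing up curves in $S$. Put
$$\Xi=C+\sum_{i=1}^3(D_i+\sigma D_i),\qquad A=\sum_{i=1}^2(A_i+\sigma A_i),\qquad N=-K_S-\Xi.$$
By (10) and (11), $2N\sim A$. Hence $N^2=-2$, $K_S\cdot N=0$ and $\chi(N)=0$.

We have $h^0(N)=0$ because $h^0(-K_S)=0$. We have $h^2(N)=0$ because $(K_S-N)\cdot\Phi=-2$. Therefore $H^1(S,N)=0$.

Let $\mu:Z'\to Z$ blow up the seven components of $\Xi$ one after another, each regarded as a curve in the current strict transform of $S$. The final strict transform $S'$ is isomorphic to $S$. For a component $\Gamma$ of $\Xi$, let $G_\Gamma$ be the total transform in $Z'$ of its exceptional divisor. Then
$$\mu^*S=S'+\sum_\Gamma G_\Gamma,\qquad G_\Gamma|_{S'}=\Gamma,\qquad S'|_{S'}\sim N.$$

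Since $H^1(\mathcal O_{Z'})=H^1(S,N)=0$, we have $H^1(\mathcal O_{Z'}(S'))=0$. So the section of $2N$ defining $A$ lifts to a section of $\mathcal O_{Z'}(2S')$. Its divisor and $2S'$ span a pencil with base locus $A$.

A general member $R$ of this pencil cuts $S'$ in the smooth reduced curve $A$. It is therefore smooth along $A$, and it is smooth elsewhere by Bertini's theorem.

For $\Gamma\in\{C,D_1,D_2,D_3\}$ and $i=1,2$, define effective divisors on $R$ by
$$\theta(\Gamma)=G_\Gamma|_R,\qquad\theta(A_i)=2A_i,$$
and extend $\theta$ linearly. Then $\theta$ doubles all intersection numbers. Indeed, $R\sim2S'$ and $S'|_R=A$ give
$$
\begin{aligned}
\theta(\Gamma)\cdot\theta(\Gamma')&=G_\Gamma\cdot G_{\Gamma'}\cdot2S'=2(\Gamma\cdot\Gamma')_S,\\
\theta(\Gamma)\cdot\theta(A_i)&=2\,G_\Gamma\cdot A_i=2(\Gamma\cdot A_i)_S,\\
\theta(A_i)^2&=4\,S'\cdot A_i=4\,N\cdot A_i=-4=2(A_i^2)_S,
\end{aligned}
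$$
and $A_1$, $A_2$ are disjoint. For large $k$, the effective divisor $\theta(C+k\Phi_0)$ therefore has self-intersection
$$2(C^2+4k)>0.$$
By Riemann–Roch it is big on some connected component of $R$. Its support lies in $\mu^*S|_R$, so $\mu^*F$ is big on that component as well.

Resolve the pencil to a morphism $g:\widehat Z\to\mathbb P^1$, and let $\mathcal L$ be the pull-back of $F$. For a very general $\lambda\in\mathbb P^1$, Grauert's theorem shows that
$$g_*\mathcal L^{\otimes d}\otimes\mathbb C(\lambda)\to H^0(g^{-1}(\lambda),\mathcal L^{\otimes d})$$
is surjective for all $d$. Each $g_*\mathcal L^{\otimes d}$ becomes globally generated after a twist on $\mathbb P^1$. Hence ratios of sections on $g^{-1}(\lambda)$ extend to meromorphic functions on $\widehat Z$.

Since $\mathcal L$ is big on a component of $g^{-1}(\lambda)$, two such functions are independent on that component. Together with $g$, they give three algebraically independent meromorphic functions. Hence $a(Z)=3$. ∎
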